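\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\begin{document}

\title{Expanders and the Novikov conjecture for groups of diffeomorphisms}
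\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countable group of diffeomorphisms of a compact smooth manifold satisfies the strong Novikov conjecture, with arbitrary coefficients, and the coarse Baum--Connes conjecture. No discreteness is assumed.

The proof has two independent parts. We show that the Cayley graphs of such a group contain no expanders, and that both conjectures hold for every countable group whose Cayley graphs contain no expanders.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countable group. According to the Novikov conjecture, the higher signatures of a closed oriented manifold with fundamental group $\Gamma$ depend only on its oriented homotopy type. Higher index theory derives this from the \emph{strong Novikov conjecture}, that is, from the injectivity of the Baum--Connes assembly map
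$$
K^\Gamma_*(\underline E\Gamma)\longrightarrow K_*\bigl(C^*_r(\Gamma)\bigr).
$$
A recent preprint \cite{OAI} constructs a group for which this map is not injective. One of the main classes for which the question has been open consists of the countable subgroups of $\Diff(M)$, the group of smooth diffeomorphisms of a compact manifold $M$.

For these groups, Connes \cite{Connes} proved the homotopy invariance of the higher signatures given by Gelfand--Fuchs classes. Gong, Wu and Yu \cite{GWY} obtained the rational strong Novikov conjecture for geometrically discrete groups of volume-preserving diffeomorphisms. Gong, Wu, Xie and Yu \cite{GWXY} extended this to $\mu$-discrete groups and proposed the case of all countable subgroups as a goal. Tian and Yu \cite{TY} treated groups that embed coarsely into $L^p$-spaces of Riemannian metrics.

Most recently, Deng and Tian \cite{DT} proved the strong Novikov conjecture and the coarse Baum--Connes conjecture for \emph{higher-order $\mu$-discrete} subgroups. Their hypothesis is that, for some finite measure $\mu$ on $M$, some $r\geq1$ and some $p<\infty$,
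$$
\inf_{\tau\in\Gamma}\bigl\|\log\kappa_r(\gamma,\cdot)\bigr\|_{L^p(\tau_*\mu)}\longrightarrow\infty
\qquad\text{as }\gamma\to\infty,\qquad\qquad(*)
$$
where $\kappa_r(\gamma,x)\geq1$ is the bi-Lipschitz constant of the $r$-th order derivative of $\gamma^{-1}$ at $x$. This condition forces $\Gamma$ to be discrete in the $C^\infty$-topology. At the other extreme, groups of isometries are covered by the work of Guentner, Higson and Weinberger \cite{GHW} on subgroups of Lie groups.

In this paper we remove the discreteness hypothesis altogether. Our main theorem reads as follows.

\begin{thm}\label{main}
Let $M$ be a compact smooth manifold, possibly with boundary, and let $\Gamma$ be any countable subgroup of $\Diff(M)$. Then, for every $\Gamma$-$C^*$-algebra $A$, the assembly map
$$
K^\Gamma_*(\underline E\Gamma;A)\longrightarrow K_*(A\rtimes_r\Gamma)
$$
is injective. In particular, the Novikov conjecture holds for $\Gamma$.

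Moreover, $\Gamma$ with any proper left-invariant metric satisfies the coarse Baum--Connes conjecture.
\end{thm}

Our approach uses a condition weaker than coarse embeddability. For a finite symmetric set $S\subset\Gamma$, consider the graph on $\Gamma$ with edges $\{q,sq\}$, $s\in S$. We say that $\Gamma$ \emph{contains expanders} if there are such a set $S$, a constant $c>0$ and finite sets $X_j\subset\Gamma$ with $|X_j|\to\infty$ such that every $B\subset X_j$ with $|B|\leq|X_j|/2$ is joined to $X_j\setminus B$ by at least $c|B|$ edges. Theorem~\ref{main} is the conjunction of two results.

\begin{thm}\label{geom}
A countable group of diffeomorphisms of a compact smooth manifold contains no expanders.
\end{thm}

\begin{thm}\label{kthm}
Every countable group that contains no expanders satisfies the conclusions of Theorem~\ref{main}.
\end{thm}

For Theorem~\ref{geom}, we use random families of higher-order jets to show that expanders in $\Diff(M)$ would subconverge to a probability measure on $\Diff^3(M)$. These families play the role of Shavgulidze's quasi-invariant measures \cite{Sha}, but we construct them directly. Expansion forces the limit measure to live on countably many cosets of a Lie group, which contradicts \cite{GHW}.

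Theorem~\ref{kthm} was proved by Yu \cite{Yu} and Skandalis, Tu and Yu \cite{STY} for groups that embed coarsely into Hilbert space. Arzhantseva and Tessera \cite{AT} found groups without expanders that admit no such embedding, and Deng, Wang and Yu \cite{DWY} proved the coarse Baum--Connes conjecture for those examples from their extension structure. We use the algebra of Higson, Kasparov and Trout \cite{HKT}. The use of nonlinear Bott maps goes back to Kasparov and Yu \cite{KY}, and that of probability measures as parameters to Higson \cite{H00}; see also \cite{TY}. The new point is that a suitable Bott map exists as soon as there are no expanders.

Section~2 contains the proof of Theorem~\ref{geom}. In Section~3 we construct the Bott maps and prove Theorems~\ref{kthm} and~\ref{main}. Section~4 gives examples and shows that compactness of $M$ is needed.

\section{Higher-order frames and expanders in diffeomorphism groups}

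This section is devoted to Theorem~\ref{geom}. We first extend the notion of expander to probability measures. We then construct random higher-order frames, use them to pass to a limit, and determine the structure of the limit. Until the last subsection, $M$ is a closed Riemannian manifold of dimension $n\geq1$.

\subsection{Expanding measures}

We write $\|\cdot\|$ for the total variation norm, so that mutually singular probability measures are at distance $2$. Left and right translates of a measure $\nu$ are written $g\nu$ and $\nu g$.

Let $G$ be a Polish group, $S\subset G$ a finite symmetric set, and $\nu$ a Borel probability measure on $G$. Put
$$
\omega_s:=\nu\wedge s^{-1}\nu,\qquad
e(B,B'):=\sum_{s\in S}\omega_s(B\cap s^{-1}B').
$$
Since $s\omega_s=\omega_{s^{-1}}$, we have $e(B,B')=e(B',B)\leq|S|\nu(B)$.

\begin{defn}
For $0<c\leq1$, the measure $\nu$ is \emph{$c$-expanding} if $e(B,G\setminus B)\geq c\,\nu(B)\nu(G\setminus B)$ for every Borel set $B$.
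\end{defn}

Thus $\Gamma$ contains expanders exactly when, for some $S$ and $c$, it has arbitrarily large finite subsets whose uniform measures are $c$-expanding. Integration over level sets shows that $\nu$ is $c$-expanding if and only if
\begin{equation}\label{poincare}
c\iint|F(g)-F(g')|\,d\nu(g)\,d\nu(g')\leq\sum_{s\in S}\int|F(sg)-F(g)|\,d\omega_s(g)
\end{equation}
for all $F\in L^1(\nu)$. As $\omega_s\leq\nu$ and $s\omega_s\leq\nu$, it suffices to check this for bounded continuous $F$.

The inequality extends to Hilbert-valued maps, because Hilbert space embeds isometrically into $L^1$. It also extends, with the norm $\|\cdot\|$, to Borel families of probability measures on a standard Borel space: apply it to the masses of the parts of a finite partition, sum, and refine the partition.

We need the following form of the usual pruning lemma for expanders.

\begin{lem}\label{prune}
Let $\nu$ be $c$-expanding, and let $A$ be a Borel set with $\nu(G\setminus A)\leq c/(32|S|)$. Then there is a Borel set $A'\subset A$ with $\nu(A')\geq1/2$ such that $\nu$ conditioned on $A'$ is $c/8$-expanding.
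\end{lem}

\begin{proof}
Consider the Borel sets $B\subset A$ with $\nu(B)\leq3/4$ and $e(B,A\setminus B)\leq\frac c8\nu(B)$. Each of them satisfies
$$
\tfrac c4\nu(B)\leq e(B,G\setminus B)\leq\tfrac c8\nu(B)+\tfrac c{32},
$$
and hence $\nu(B)\leq1/4$. This family is closed under increasing countable unions, so it has a member $B$ that is maximal up to null sets. Put $A'=A\setminus B$. If $B'\subset A'$ and $0<\nu(B')\leq1/2$, then $e(B',A'\setminus B')>\frac c8\nu(B')$, since otherwise $B\cup B'$ would belong to the family.
\end{proof}

\subsection{Random higher-order frames}

An \emph{$r$-frame} of $M$ is the $r$-jet at $0$ of a local diffeomorphism $\R^n\to M$, and its \emph{base point} is the image of $0$. These frames form a bundle $F^rM\to M$, on which diffeomorphisms act by composition. For a family $u=(u_a)$ of frames, let $B_u$ be the closure of the set of their base points. Put $I_t=[-t,t]^n$.

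\begin{lem}\label{jets}
Let $r\geq2$, $k=4n+2r+1$ and $\eps>0$. There are a countable set $\cT$, a compact set $\cQ_0\subset F^r\R^n$ lying over $I_2$, a probability measure $\lambda$ on $\cQ_0^{\cT}$ and a number $\eta>0$ such that:
\begin{enumerate}
\item $B_u\supset I_1$ for $\lambda$-almost every $u$;
\item $\|\sigma_*\lambda-\lambda\|\leq\eps$ for every smooth $\sigma:I_2\to\R^n$ with $\|\sigma-\id\|_{C^{k+1}}\leq\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the sup norm on $\R^n$, and $C$ denotes constants depending only on $n$ and $r$. Put $\delta_j=2^{-2^j}$. The integer $j_0$ will be large in terms of $n$, $r$ and $\eps$.

\textbf{Step one}. We construct $\lambda$.

The set $\cT$ is the set of nodes of a forest. There is one node of level $j_0$ at each point of $\delta_{j_0}\mathbb Z^n\cap I_1$. A node of level $j-1$ at position $v'$ has one child at each point of $\delta_j\mathbb Z^n$ within distance $3\delta_{j-1}$ of $v'$. There are at most $7^{nj}\delta_j^{-n}$ nodes of level $j$, and all positions lie in $I_{3/2}$.

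Throughout, $a$ is a node of level $j$ at position $v$, its parent $b$ has position $v'$, and
$$
\Delta:=\delta_{j-2},\qquad\delta:=\delta_{j-1}=\Delta^2,\qquad\delta_j=\Delta^4.
$$
By \emph{$\delta$-coordinates} we mean the coordinate $(w-v)/\delta$, used in both source and target.

Let $T_v$ denote the Taylor polynomial of degree $k$ at $v$. Norm the polynomial maps $\R^n\to\R^n$ of degree at most $k$ by the sum of the norms of their coefficients. Choose such polynomials $z_a$ independently, with $z_a$ uniform in the ball of radius $\delta^r$. Define
\begin{equation}\label{recursion}
\theta_a(w):=w+\delta\,z_a\Bigl(\frac{w-v}{\delta}\Bigr),\qquad
p_a:=T_v(p_b\circ\theta_a),
\end{equation}
where for $j=j_0$ we take $p_b=\id$ and $v'=v$. Let $u_a$ be the $r$-jet at $0$ of $w\mapsto p_a(v+w)$, and let $\lambda$ be the law of $(u_a)$.

We claim that
$$
N_a:=\max_{0\leq i\leq k}\delta^{(i-r)_+}\bigl|D^i(p_a-\id)(v)\bigr|\leq\frac1{100}.
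$$
Suppose this holds for $b$, with $N_b=0$ if $j=j_0$. Expanding the polynomial $p_b$ at $v'$ and using $\delta/\Delta=\Delta$, we get
\begin{equation}\label{parent}
\delta^{(i-r)_+}\bigl|D^i(p_b-\id)(w)\bigr|\leq N_b+C\Delta
\qquad(i\geq0,\ |w-v'|\leq5\delta).
\end{equation}
So, in $\delta$-coordinates, the derivatives of $p_b$ of positive order are bounded by $C$ on the unit ball, while $\theta_a=\id+z_a$. The derivatives of $p_b\circ\theta_a-p_b$ at $0$ of order at most $k$ are therefore bounded by $C\delta^r$. In the original coordinates, the $i$-th one is bounded by $C\delta^{r+1-i}$. Thus $N_a\leq N_b+C\Delta$. Since $\sum_{j\geq j_0}\delta_{j-2}$ is as small as we wish, the claim follows by induction. It shows that all $u_a$ lie in one compact set $\cQ_0$ of frames over $I_2$.

\textbf{Step two}. We prove (1).

Let $y\in I_1$ and suppose that $|y-p_b(v')|\leq\delta$. By \eqref{parent}, $|Dp_b-I|\leq1/10$ within distance $5\delta$ of $v'$. Hence $y=p_b(w)$ for some $w$ with $|w-v'|\leq2\delta$. Choose a child $a$ of $b$ with $|v-w|\leq\delta_j/2$. Since $|\theta_a(v)-v|\leq\delta^{r+1}\leq\delta_j/10$, we get $|y-p_a(v)|\leq\delta_j$. The same argument with $w=y$ starts this induction at level $j_0$. Therefore $y\in B_u$.

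\textbf{Step three}. We prove (2), assuming $\eta\leq1/100$.

Put $p'_a=T_v(\sigma\circ p_a)$ for every node, and $p'_b=\id$ if $j=j_0$. Near $v'$, let
$$
\tau:=(p'_b)^{-1}\circ\sigma\circ p_b.
$$
Suppose that $j>j_0$. Center the source at $v'$ and the target at $\sigma(p_b(v'))$, and rescale both by $\Delta^{-1}$. By the bound on $N_b$, the maps $\sigma\circ p_b$ and $p'_b$ then have $C^{k+1}$-norm at most $C$ on the unit ball. They have the same $k$-jet at $0$, with linear part within $1/10$ of the identity. By the inverse function theorem, $\tau$ is defined on the ball of radius $1/C$, has $C^{k+1}$-norm at most $C$ there, and agrees with the identity to order $k$ at $0$. Rescaling by a further factor $\Delta^{-1}$, we obtain
\begin{equation}\label{tau}
\|\tau-\id\|_{C^{k+1}}\leq C\Delta^k\quad\text{on the unit ball, in $\delta$-coordinates.}
\end{equation}

For all $j\geq j_0$, define $z'_a$ by $\id+z'_a=T_0(\tau\circ(\id+z_a))$ in $\delta$-coordinates, and let $\theta'_a$ be the corresponding map. Then
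$$
T_v(p'_b\circ\theta'_a)=T_v(\sigma\circ p_b\circ\theta_a)=p'_a.
$$
So $\sigma u$ is produced from $(z'_a)$ by the recursion \eqref{recursion}, and it suffices to compare the laws of $(z_a)$ and $(z'_a)$.

Fix the variables at the ancestors of $a$, where $j>j_0$. By \eqref{tau}, we have $z'_a=z_a+h(z_a)$ with $\|h\|_{C^1}\leq C\Delta^k$. Such a map is injective, has Jacobian $1+O(\Delta^k)$, and moves points by at most $C\Delta^k$. It therefore changes the uniform measure on the ball of radius $\delta^r$ by at most
$$
C\Delta^k\delta^{-r}=C\Delta\,\delta_j^{\,n}.
$$
The sum of these errors over all nodes of level greater than $j_0$ is at most $C\sum_{j>j_0}7^{nj}\delta_{j-2}\leq\eps/2$. Now fix $j_0$. At the finitely many nodes of level $j_0$ we have $\tau=\sigma$, so their errors sum to at most $\eps/2$ once $\eta$ is small.

Enumerate the nodes level by level, and replace $z_a$ by $z'_a$ one node at a time. Conditioning on the earlier variables shows that each replacement changes the joint law by at most the error at that node. Hence all finite marginals of the two laws are within $\eps$, and so are the laws.
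\end{proof}

We now transport this measure to $M$.

\begin{prop}\label{frames}
Let $S\subset\Diff(M)$ be finite and symmetric, $r\geq2$ and $\eps>0$. There are a countable set $\cT$, a compact set $\cQ\subset F^rM$, a number $\rho>0$ and probability measures $\lambda_{x,q}$ on $(F^rM)^{\cT}$, for $x\in M$ and $q\in\Diff(M)$, such that:
\begin{enumerate}
\item $\|\lambda_{x,sq}-\lambda_{x,q}\|\leq\eps$ for all $s\in S$;
\item $\lambda_{x,q}$-almost every $u$ is \emph{adapted to $(x,q)$}, meaning that $qu_a\in\cQ$ for all $a\in\cT$ and $q(B_u)$ contains the ball $B(qx,\rho)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathsf T$ be the group of upper triangular $n\times n$ matrices with positive diagonal. Fix a linear isomorphism $\xi_x:\R^n\to T_xM$ for each $x$. By the Gram--Schmidt process, there is a unique $b_{x,q}\in\mathsf T$ for which $D_xq\circ\xi_xb_{x,q}$ is an isometry. The elements $b_{x,q}^{-1}b_{x,sq}$ lie in a compact set depending only on $S$. As $\mathsf T$ is amenable, it carries a compactly supported probability measure $m$ with $\|tm-m\|\leq\eps/2$ for all $t$ in that set.

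Let $m_{x,q}$ be the law of $\xi=\xi_xb_{x,q}t$, where $t$ has law $m$. Then $\|m_{x,sq}-m_{x,q}\|\leq\eps/2$. On the support of $m_{x,q}$, the map $D_xq\circ\xi$ and its inverse are bounded independently of $x$ and $q$. For a small $\delta>0$, consider the charts
$$
\phi_{q,\xi}(w):=q^{-1}\exp_{qx}\bigl(\delta\,D_xq(\xi w)\bigr),\qquad w\in I_3.
$$
On $I_2$ we have $\phi_{q,\xi}=\phi_{sq,\xi}\circ\sigma$ with $\sigma(w)=\delta^{-1}\psi(\delta w)$, where $\psi(0)=0$, $D\psi(0)=I$, and each derivative of $\psi$ is bounded near $0$ uniformly in $x,q,s,\xi$. Thus $\|\sigma-\id\|_{C^{k+1}}=O(\delta)$. Take $\lambda$ and $\eta$ from Lemma~\ref{jets} for $\eps/2$, fix $\delta$ so that this norm is at most $\eta$, and put
$$
\lambda_{x,q}:=\int(\phi_{q,\xi})_*\lambda\;dm_{x,q}(\xi).
$$
This gives (1). The charts $q\circ\phi_{q,\xi}$ range in a compact family, which gives (2).
\end{proof}

\begin{prop}\label{tight}
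Let $X_j\subset\Diff(M)$ be finite sets whose uniform measures are $c$-expanding with respect to a fixed $S\subset\Diff(M)$. Then there are $q_j\in X_j$ such that the uniform measures on $X_jq_j^{-1}$ form a tight sequence on the Polish group $\Diff^3(M)$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{frames} with $r=4$ and $\eps=c/|S|$. Fix $j$ and $x\in M$. By \eqref{poincare}, there is $q'\in X_j$ for which the mean of $\|\lambda_{x,q}-\lambda_{x,q'}\|$ over $q\in X_j$ is at most $1$. A $\lambda_{x,q'}$-random family is then adapted to $(x,q)$ for at least half of the $q\in X_j$ on average. So there are a family $u(x)$ and a set $U(x)\subset X_j$ with $|U(x)|\geq|X_j|/2$ such that $u(x)$ is adapted to $(x,q)$ for all $q\in U(x)$.

Choose points $x_1,x_2,\ldots$ with $x_l\notin\bigcup_{i<l}B_{u(x_i)}$ for as long as possible. If $i<l$ and $q\in U(x_i)$, then $qx_i$ and $qx_l$ are at distance at least $\rho$. After $N$ steps, some $q$ belongs to at least $N/2$ of the sets $U(x_i)$. Hence $N\leq2N_0$, where $N_0$ is the largest size of a $\rho$-separated subset of $M$. The process therefore stops, and the sets $B_{u(x_1)},\ldots,B_{u(x_N)}$ cover $M$.

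Let $S^R$ be the set of products of at most $R$ elements of $S$, and put
$$
Y_{j,R}:=X_j\cap\bigcap_{i\leq N}S^RU(x_i).
$$
By expansion, increasing $R$ by one multiplies $|X_j\setminus S^RU(x_i)|$ by at most $1-c/(2|S|)$. Thus $|Y_{j,R}|/|X_j|\to1$ as $R\to\infty$, uniformly in $j$.

If $q,q'\in Y_{j,R}$, then both $q$ and $q'$ send every frame of every $u(x_i)$ into the compact set $S^R\cQ$. So the $4$-jets of $qq'^{-1}$ and of its inverse are bounded in terms of $R$ on a dense subset of $M$, and hence everywhere. By the Arzel\`a--Ascoli theorem, the sets $Y_{j,R}Y_{j,R}^{-1}$ lie in a compact subset of $\Diff^3(M)$ that does not depend on $j$. It remains to take $q_j\in Y_{j,R_0}$, with $R_0$ so large that all these sets are nonempty.
\end{proof}

\subsection{From expanding measures to Lie groups}

In this subsection $G=\Diff^3(M)$. We use two classical theorems. By Mackey \cite[Theorem~7.1]{Mackey}, a standard Borel group with a nonzero finite measure that is quasi-invariant under right translations has a second countable locally compact group topology inducing its Borel structure. By Montgomery and Zippin \cite[Chapter~V]{MZ}, a locally compact group acting continuously and faithfully by $C^1$-diffeomorphisms on a compact manifold is a Lie group.

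\begin{prop}\label{lie}
Let $\nu$ be a $c$-expanding measure on $G$. Then $\nu(g_0L)>0$ for some $g_0\in G$ and some Borel subgroup $L<G$ that is isomorphic to a connected Lie group.
\end{prop}

\begin{proof}
Let $W$ be a closed subgroup of $G$ or an open neighborhood of $1$. For a finite measure $\alpha$ on $G$, let $\alpha^g$ be the probability measure on $W$ obtained by conditioning $\alpha$ on $gW$ and translating by $g^{-1}$. For a subgroup, conditioning means disintegration along its left cosets. In either case $\alpha^g$ is defined for $\alpha$-almost every $g$, and $(s\alpha)^{sg}=\alpha^g$. In particular $\omega_{s^{-1}}^{sg}=\omega_s^g$, so \eqref{poincare} and the triangle inequality give
\begin{equation}\label{views}
c\iint\|\nu^g-\nu^{g'}\|\,d\nu(g)\,d\nu(g')\leq2\sum_{s\in S}\int\|\nu^g-\omega_s^g\|\,d\omega_s(g).
\end{equation}
Write $f_s=d\omega_s/d\nu$.

\textbf{Step one}. We reduce to a finite-dimensional situation.

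Choose a dense sequence $(v_i)$ in $TM$ that begins with a basis of one tangent space in each component of $M$. Let
$$
\pi_l:G\longrightarrow(TM)^l,\qquad\pi_l(g):=(Dg\,v_1,\ldots,Dg\,v_l).
$$
The fibers of $\pi_l$ are the left cosets of the stabilizer of $(v_1,\ldots,v_l)$, which we take as $W$. A compact subgroup of $G$ preserves a $C^2$ Riemannian metric, and an isometry fixing a basis in each component is the identity. So for large $l$ the group $W$ has no nontrivial compact subgroup.

The $s$-th integral on the right of \eqref{views} equals $\int|f_s-\mathbb E(f_s\mid\pi_l)|\,d\nu$. The maps $\pi_l$ generate the Borel $\sigma$-algebra of $G$, so this tends to $0$ by martingale convergence. Given a small $\eta>0$, we can therefore choose $l$ so that $\kappa:=\int\nu^g\,d\nu(g)$ satisfies $\int\|\nu^g-\kappa\|\,d\nu(g)\leq\eta$.

If $g$ has law $\nu$ and then $t$ has law $\nu^g$, then $t$ has law $\kappa$, $gt$ has law $\nu$, and $t\nu^{gt}=\nu^g$. Hence the symmetric subadditive function $\ell(t):=\|t\kappa-\kappa\|$ has $\kappa$-mean at most $2\eta$. We now argue as in Fournier's theorem \cite{Fournier}. Choose a compact set $D\subset W$ with $\ell\leq1/4$ on $D$ and $\kappa(D)\geq1-9\eta>3/4$. If $\ell(t)\leq1$, then $\kappa(tD)>1/4$, so $tD$ meets $D$ and $t\in DD^{-1}$. Since $\ell\leq1/2$ on $DD^{-1}$, this set is a compact subgroup of $W$ containing $D$. Thus $D=\{1\}$.

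It follows that $\{g:\nu^g(\{1\})>1/2\}$ has measure at least $1-18\eta$. This set meets each fiber of $\pi_l$ at most once. Take a compact subset $A$ of nearly the same measure and apply Lemma~\ref{prune}. It is enough to prove the proposition for a conditioned measure. So, renaming $\nu$ and $c$, we may assume that $\nu$ is carried by a compact set $A$ on which $\pi:=\pi_l$ is injective.

\textbf{Step two}. We show that $\nu$ looks the same near most of its points.

Embed $(TM)^l$ as a closed submanifold of a Euclidean space, with the induced distance, and now take $W=\pi^{-1}(B(\pi(1),\delta))$. As $A$ is compact, there is $C_0$ such that, for $g\in A$ and small $\delta$,
$$
\pi^{-1}\bigl(B(\pi(g),\delta/C_0)\bigr)\subset gW\subset\pi^{-1}\bigl(B(\pi(g),C_0\delta)\bigr).
$$
Partition $A$ into the preimages of the cubes of a grid, with cubes of diameter $\delta/(2C_0)$, and let $Q(g)$ be the cell of $g$. Then $Q(g)\subset gW$, and $gW$ meets only cells at bounded grid distance from $Q(g)$. Summing over cells gives
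\begin{equation}\label{average}
\int\frac1{\nu(Q(g))}\int_{gW}|f|\,d\nu\;d\nu(g)\leq C\int|f|\,d\nu,
\end{equation}
with $C$ independent of $\delta$. Consequently, for every $f\in L^1(\nu)$,
\begin{equation}\label{lebesgue}
\iint|f(gt)-f(g)|\,d\nu^g(t)\,d\nu(g)\longrightarrow0\qquad\text{as }\delta\to0.
\end{equation}
Indeed, this is clear for continuous $f$, since $\pi|_A$ is a homeomorphism onto its image, and \eqref{average} allows approximation in $L^1(\nu)$.

The measure $\omega_s^g$ is the normalization of $f_s(g\,\cdot)\nu^g$, so
$$
f_s(g)\,\|\omega_s^g-\nu^g\|\leq2\int|f_s(gt)-f_s(g)|\,d\nu^g(t).
$$
Together with \eqref{views} and \eqref{lebesgue}, this yields
\begin{equation}\label{same}
\iint\|\nu^g-\nu^{g'}\|\,d\nu(g)\,d\nu(g')\longrightarrow0\qquad\text{as }\delta\to0.
\end{equation}

\textbf{Step three}. We find many $t$ for which $\nu t$ is not singular to $\nu$.

Let $m$ be the law of $(g,t)=(g,g^{-1}g')$ under $\nu\otimes\nu$, and let $\bar m$ be the law of $t$. Then $m$ is invariant under the involution $\iota(g,t)=(gt,t^{-1})$, and $\bar m$ is invariant under inversion. By the Lebesgue decomposition, there is a $\nu\otimes\bar m$-conull Borel set $\Sigma$ with $m|_\Sigma\ll\nu\otimes\bar m$. Consider the probability measures
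$$
m_\delta:=\frac{\mathbf 1[t\in W]}{\nu(gW)}\,m,\qquad
m'_\delta:=\frac{\mathbf 1[gt\in Q(g)]}{\nu(Q(g))}\,m.
$$
Both have first marginal $\nu$, and $m'_\delta$ is $\iota$-invariant. By \eqref{same}, the distance from $m_\delta$ to the product of its marginals tends to $0$. That product is absolutely continuous with respect to $\nu\otimes\bar m$, so $m_\delta(\Sigma^c)\to0$.

By \eqref{average}, the ratio $\nu(gW)/\nu(Q(g))$ has $\nu$-mean at most $C$. Hence
$$
m'_\delta(\Sigma^c)\leq C/T+T\,m_\delta(\Sigma^c)\qquad\text{for every }T>0,
$$
and $m'_\delta(\Sigma^c)\to0$. By $\iota$-invariance, $m'_\delta(\Sigma\cap\iota\Sigma)>0$ for small $\delta$, and so $m(\Sigma\cap\iota\Sigma)>0$.

Write the restriction of $m$ to $\Sigma\cap\iota\Sigma$ as $\varphi(g,t)\,d\nu(g)\,d\bar m(t)$. Its $\iota$-invariance says that, for $\bar m$-almost every $t$, the right translate of $\varphi(\cdot,t)\nu$ by $t$ is $\varphi(\cdot,t^{-1})\nu$. Thus $\nu t$ is not singular to $\nu$ for a set of $t$ of positive $\bar m$-measure.

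\textbf{Step four}. We construct the Lie group.

Let $\tilde\nu=\sum_{\gamma\in\langle S\rangle}c_\gamma\,\gamma\nu$, with positive weights of sum $1$. Since $\nu$ is expanding, $\tilde\nu$ is quasi-invariant and ergodic for the left action of $\langle S\rangle$. So is each right translate $\tilde\nu t$. Two such measures are either equivalent or singular. Therefore
$$
L':=\{t:\tilde\nu t\sim\tilde\nu\}=\{t:\|\tilde\nu t-\tilde\nu\|<2\}
$$
is a Borel subgroup, and $\bar m(L')>0$ by Step three. Hence $\nu(gL')>0$ for some $g$.

The restriction of $g^{-1}\tilde\nu$ to $L'$ is nonzero and quasi-invariant under right translations. Mackey's theorem makes $L'$ a second countable locally compact group. Its inclusion into $G$ is a Borel homomorphism of Polish groups, hence continuous. So $L'$ is a Lie group. Its identity component $L$ has countable index, and some coset $g_0L$ has positive measure.
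\end{proof}

\subsection{Absence of expanders}

\begin{proof}[Proof of Theorem~\ref{geom}]
We may assume that $M$ is closed. Indeed, if $\phi\geq0$ is a defining function for $\partial M$, then $\Diff(M)$ acts smoothly and faithfully on the closed manifold $\{(x,y)\in M\times\R:y^2=\phi(x)\}$ by
$$
\gamma(x,y)=\Bigl(\gamma x,\;y\sqrt{\phi(\gamma x)/\phi(x)}\Bigr),
$$
because $(\phi\circ\gamma)/\phi$ extends to a smooth positive function on $M$.

Suppose that $\Gamma$ contains finite sets $X_j$, with $|X_j|\to\infty$, whose uniform measures $\nu_j$ are $c$-expanding. Right translation preserves this property. By Proposition~\ref{tight}, we may therefore assume that $\nu_j\to\nu$ weakly on $G=\Diff^3(M)$, and that $\omega_{j,s}:=\nu_j\wedge s^{-1}\nu_j$ converges weakly to some $\omega'_s$. Then $\omega'_s\leq\nu\wedge s^{-1}\nu$. Passing to the limit in \eqref{poincare} for bounded continuous $F$ shows that $\nu$ is $c$-expanding.

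Take $g_0$ and $L$ from Proposition~\ref{lie}. The set $\Gamma g_0L$ is invariant and has positive measure, so it is conull. Put $\Lambda=\Gamma\cap g_0Lg_0^{-1}$. Sending $\gamma g_0L$ to $\gamma\Lambda$ defines an equivariant Borel map $\chi:\Gamma g_0L\to\Gamma/\Lambda$.

Let $\eta=c^2/(64|S|^2)$. Choose a map $\chi':G\to\Gamma/\Lambda$ with finite range, whose level sets have $\nu$-null boundaries, such that $\nu(\chi'\neq\chi)<\eta$. The set
$$
\{g:\chi'(sg)\neq s\chi'(g)\}
$$
has $\omega'_s$-null boundary and $\omega'_s$-measure less than $2\eta$. So its $\omega_{j,s}$-measure is less than $2\eta$ for large $j$. Apply \eqref{poincare} on $X_j$ to the Dirac masses at the points $q^{-1}\chi'(q)\in\Gamma/\Lambda$. We find that $q^{-1}\chi'(q)$ equals a fixed coset $\gamma_j\Lambda$ outside a set of $\nu_j$-measure at most $2|S|\eta/c=c/(32|S|)$.

Lemma~\ref{prune} now gives sets $X'_j\subset X_j$ with $|X'_j|\geq|X_j|/2$, whose uniform measures are $c/8$-expanding, such that
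$$
X'_j\gamma_j\subset F\Lambda,
$$
where $F$ is a finite set of representatives for the range of $\chi'$. In a proper right-invariant metric on $\Gamma$, the set $F\Lambda$ lies within bounded distance of $\Lambda$. The group $\Lambda$ is a countable subgroup of a connected Lie group, so it embeds coarsely into Hilbert space \cite{GHW}. Hence so does $F\Lambda$. By \eqref{poincare} for this embedding, half of all pairs in $X'_j\gamma_j$ are at distance bounded independently of $j$. This is impossible, since $|X'_j|\to\infty$.
\end{proof}

\section{Groups without expanders and nonlinear Bott maps}

In this section $\Gamma$ is any countable group that contains no expanders. We first assign to the elements of $\Gamma$ slowly varying self-maps of a Euclidean space, so that distant elements have no common approximate fixed point. The associated Bott maps then factor through proper algebras, which proves Theorem~\ref{kthm}.

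\subsection{Slowly varying maps}

Fix a proper length function on $\Gamma$, and put $d(q,q')=|q'q^{-1}|$. Fix also a finite symmetric set $S$, whose elements have length at most $R_S$, with $R_S\geq1$. Edges are those of the graph defined by $S$. A map from a subset of $\Gamma$ to a normed space is \emph{$\eps$-slow} if it varies by at most $\eps$ along each edge. We always take $\eps\leq1$.

The first paragraph of the next proof is the familiar relation between expanders and small separators; compare Hume \cite{Hume}.

\begin{lem}\label{partition}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $Y\subset\Gamma$ be finite, and let $m:Y\to[0,\delta]$ have total mass at most $2$. Then there is a random partition of $Y$ into blocks of $m$-mass at most $\eps$ that cuts each edge with probability at most $\eps$.
\end{lem}

\begin{proof}
Put $T=8|S|/\eps$, $\alpha=\eps e^{-T}/8$ and $c=\alpha/(1+\log_2(1/\alpha))$. As $\Gamma$ contains no expanders, there is $n_1$ such that every finite set with at least $n_1$ elements can be split in two by cutting fewer than $c|B|$ edges, where $B$ is the smaller part. Let $|V|\geq n_0:=n_1/\alpha$. Split $V$ repeatedly until all parts have at most $\alpha|V|$ elements. A vertex lies in the smaller part at most $1+\log_2(1/\alpha)$ times, so at most $\alpha|V|$ edges are cut.

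Put $\delta=\eps/n_0$. By the minimax theorem, it suffices to find, for each probability measure $\omega$ on the edges of $Y$, one partition with blocks of mass at most $\eps$ whose cut edges have $\omega$-weight at most $\eps$. Let
$$
w(q):=m(q)+\sum_{e\ni q}\omega(e),
$$
so that $w(Y)\leq4$. Make each vertex with $w=0$ a block. Group the others according to the interval containing $\log w(q)$ in a randomly shifted tiling of $\R$ by intervals of length $T$. An edge $\{q,q'\}$ with $0<w(q)\leq w(q')$ contributes at most
$$
T^{-1}w(q)\log\bigl(w(q')/w(q)\bigr)\leq T^{-1}w(q')
$$
to the expected cut weight. So some shift cuts weight at most $4|S|/T=\eps/2$.

A group $V$ with fewer than $n_0$ elements has $m$-mass at most $\eps$, and we keep it as a block. We split every other group as in the first paragraph. Since $w$ varies on $V$ by a factor at most $e^T$, both the weight cut inside $V$ and the mass of each part are at most $\alpha e^Tw(V)=\eps w(V)/8$. Summing over $V$ completes the proof.
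\end{proof}

For $P\in\R^Y$ and a map $g$ from $Y$ to a vector space, write $P(g)=\sum_{y}P(y)g(y)$.

\begin{lem}\label{signed}
For every $\eps>0$ there are $R$ and $C$ with the following property. For every finite $Y\subset\Gamma$ and every $P\in\R^Y$, there is an $\eps$-slow map $g$ from $Y$ to a real Hilbert space such that $|g|\leq C$, $|P(g)|\leq C$, and
$$
\{q\in Y:|g(q)-P(g)|\leq1/4\}
$$
is empty or has diameter at most $R$.
\end{lem}

\begin{proof}
If $P(g)=2$ for some $\eps$-slow $g:Y\to[-1,1]$, then this $g$ works. Otherwise the Hahn--Banach theorem gives a decomposition
\begin{equation}\label{dual}
P=P_1+\sum_{e=\{q,q'\}}c_e(\delta_q-\delta_{q'}),\qquad\|P_1\|_1+\eps\sum_e|c_e|\leq2,
\end{equation}
where $e$ runs over the edges of $Y$ and $\delta_q$ is the basis vector at $q$.

Put $\eps_1=\eps/100$, and let $\delta$ be given by Lemma~\ref{partition} for $\eps_1^2/2$. The set $Z=\{|P_1|>\delta\}$ has at most $2/\delta$ elements. Apply that lemma to $m=|P_1|\mathbf 1_{Y\setminus Z}$. Let $g_0(q)$ be the basis vector indexed by the random block of $q$, viewed as a unit vector in the Hilbert space of square-integrable random vectors. Then $g_0$ is $\eps_1$-slow. With $R_1=R_S/\eps_1$, the map
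$$
g_1(q):=\min\{1,d(q,Z)/R_1\}\,g_0(q)
$$
is $2\eps_1$-slow and vanishes on $Z$; here $d(q,\emptyset)=\infty$. We have
$$
|P_1(g_1)|^2\leq\mathbb E\sum_{\text{blocks }B}m(B)^2\leq\eps_1^2,
$$
so \eqref{dual} gives $|P(g_1)|\leq\eps_1+4\eps_1/\eps\leq1/20$. Hence $|g_1(q)-P(g_1)|\leq1/4$ implies $d(q,Z)<R_1$.

Finally, put $R=R_1\max\{4,\sqrt{2/\delta}\}$ and
$$
g_2(q):=\bigl(\min\{1,d(q,z)/R\}\bigr)_{z\in Z}\in\R^Z.
$$
This map is $\eps_1$-slow. If $d(q,z)<R_1$ for some $z\in Z$ and $|g_2(q)-g_2(q')|\leq1/2$, then $d(q',z)\leq3R/4$, so $d(q,q')\leq R$. Thus $g=g_1\oplus g_2$ is as required, with $|g|\leq1+\sqrt{2/\delta}$ and $|P(g)|\leq2\sup|g|+2$.
\end{proof}

Let $H$ be a real inner product space of countable dimension. A map $f:H\to H$ is of \emph{finite type} if $f=f_0\circ\pi_W$, where $\pi_W$ is the orthogonal projection onto a finite-dimensional subspace $W$ and $f_0:W\to W$ is bounded and continuous.

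\begin{prop}\label{maps}
For every finite symmetric $S$ and every $\eps>0$, there are a real inner product space $H_0$ of countable dimension, a number $R$, and uniformly bounded maps $f_q:H_0\to H_0$ of finite type, $q\in\Gamma$, such that:
\begin{enumerate}
\item $\|f_{sq}-f_q\|_\infty\leq\eps$ for all $s\in S$ and $q\in\Gamma$;
\item if $|P-f_q(P)|<1$ and $|P-f_{q'}(P)|<1$ for some $P\in H_0$, then $d(q,q')\leq R$.
\end{enumerate}
\end{prop}

If the maps $f_q$ were required to be constant, this would characterize coarse embeddability into Hilbert space.

\begin{proof}
Put $\eta=\eps/100$, and take $R$ and $C$ from Lemma~\ref{signed} for $\eta$.

\textbf{Step one}. We treat a finite set $Y\subset\Gamma$.

Given $P_0\in\R^Y$, take $g$ from Lemma~\ref{signed} and let $Q(v)=|v(g)|^2$. This is a positive semidefinite quadratic form on $\R^Y$. For all $P$ near $P_0$:
\begin{enumerate}
\item[(a)] $Q(\delta_q-\delta_{q'})\leq\eta^2$ for every edge $\{q,q'\}$ of $Y$;
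\item[(b)] any two points $q\in Y$ with $Q(P-\delta_q)\leq1/16$ are within distance $R$;
\item[(c)] $Q(P-\delta_q)\leq(2C+1)^2$ for all $q\in Y$.
\end{enumerate}
On the region $|P|>4/\eta$, the form $Q_\infty(v)=\eta^2|v|^2/4$ satisfies (a) and (b). A partition of unity combines these forms into a continuous family $Q_P$, with $Q_P=Q_\infty$ for $|P|\geq6/\eta$. Each $Q_P$ satisfies (a). If $Q_P(P-\delta_q)$ and $Q_P(P-\delta_{q'})$ are both at most $1/32$, then one of the forms occurring at $P$ has both values at most $1/16$, and so $d(q,q')\leq R$.

Regard $Q_P$ as a positive operator on $\R^Y$, and put
$$
V_q(P):=Q_P^{1/2}(P-\delta_q),\qquad f^Y_q(P):=P-6\,V_q\Bigl(\frac{P}{3\eta}\Bigr).
$$
Then $|V_q(P)|^2=Q_P(P-\delta_q)$, so the continuous maps $f_q^Y$ satisfy (2). By (a), they vary by at most $6\eta$ along edges. The difference $V_q(P)-\eta P/2$ has norm $\eta/2$ when $|P|\geq6/\eta$, and at most $\max\{2C+1,4\}+3$ otherwise. Hence $\|f^Y_q\|_\infty\leq C_1$, with $C_1$ independent of $Y$.

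\textbf{Step two}. We assemble these maps over annuli.

Choose $1$-Lipschitz functions $\chi,\psi:\R\to[0,1]$ such that $\chi=1$ on $[-1,1]$, $\chi=0$ outside $(-2,2)$, $\psi=1$ on $[-2,2]$, and $\psi=0$ outside $(-3,3)$. For $\ell\geq R_S$ and $i\in\mathbb N$, put
$$
t_i(q):=|q|/\ell-i,\qquad Y_i:=\{q:|t_i(q)|\leq4\}.
$$
Let $H_0$ be the algebraic orthogonal sum of the spaces $\R^{Y_i}\oplus\R$, and write $P_i$ for the $\R^{Y_i}$-component of $P$. Define the $i$-th component of $f_q(P)$ to be
$$
\bigl(\psi(t_i(q))\,f_q^{Y_i}(P_i),\;2\chi(t_i(q))\bigr),
$$
or zero if $q\notin Y_i$. These maps are of finite type and uniformly bounded. Along an edge, at most seven components change, each by at most $6\eta+(C_1+2)R_S/\ell$. This gives (1) for large $\ell$.

In the situation of (2), choose $i$ with $\chi(t_i(q))=1$. Since $|f_q(P)-f_{q'}(P)|<2$, we have $\chi(t_i(q'))>0$. So $\psi(t_i(q))=\psi(t_i(q'))=1$, and Step one for $Y_i$ gives $d(q,q')\leq R$.
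\end{proof}

\subsection{Factorization through proper algebras}

We identify all the spaces $H_0$ above with a single one. After replacing $H_0$ by $H_0\oplus H_0$, with $f_q$ acting through the first summand, we may assume that it has a complex structure. Let $H=\bigoplus_\Gamma H_0$ be the algebraic sum, with the action $(\gamma P)_g=P_{\gamma^{-1}g}$. All tensor products of $C^*$-algebras are minimal.

\begin{constr}
We recall the algebra of \cite{HKT}. Grade $\cS=C_0(\R)$ by parity, and let $X$ be multiplication by the coordinate $t$. For a finite-dimensional subspace $W\subset H$, put
$$
\cA(W):=\cS\hot C_0\bigl(W,\operatorname{Cliff}_{\mathbb C}(W)\bigr),
$$
and let $C_W$ be the inclusion $W\to\operatorname{Cliff}_{\mathbb C}(W)$, viewed as an unbounded multiplier. For $W'\perp W$, the connecting map $\cA(W)\to\cA(W'\oplus W)$ sends $\phi\hot a$ to $\phi(X\hot1+1\hot C_{W'})\hot a$. Let $\cA$ be the direct limit, regarded as an ungraded $\Gamma$-$C^*$-algebra.

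For a map $f=f_0\circ\pi_W$ of finite type, define a $*$-homomorphism
$$
\beta_f:\cS\longrightarrow\cA,\qquad\beta_f(\phi):=\phi\bigl(X\hot1+1\hot(C_W-f_0)\bigr).
$$
It is unchanged when $W$ is enlarged, and $\gamma\circ\beta_f=\beta_{\gamma f\gamma^{-1}}$. We write $\beta=\beta_0$.
\end{constr}

We need three properties of these maps.
\begin{enumerate}
\item[(B1)] For fixed $\phi$, the element $\beta_f(\phi)$ depends uniformly continuously on $f$ in the norm $\|\cdot\|_\infty$. This follows from the resolvent identity for $\phi=(t\pm i)^{-1}$, and these two functions generate $\cS$.
\item[(B2)] For even $\phi$, the element $\beta_f(\phi)$ is the scalar function $\phi\bigl(\sqrt{t^2+|P-f(P)|^2}\bigr)$, and is central in $\cA$.
\item[(B3)] For each finite subgroup $F<\Gamma$ and each $F$-$C^*$-algebra $D$, the map $\beta\otimes\id_D$ is an isomorphism on $K^F_*$. Non-equivariantly, $\beta$ is a $KK$-equivalence.
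\end{enumerate}
To see (B3), note that the $F$-invariant complex subspaces $W$ are cofinal. For these, $\cA(W)\cong C_0(\R\times W)\otimes\operatorname{End}(\Lambda^*W)$, and $\cS\to\cA(W)$ represents the usual equivariant Bott class. The first assertion follows by continuity of $K$-theory. The second then follows from the universal coefficient theorem.

Let $E$ be the set of finitely supported probability measures on $\Gamma$, with the left translation action. For a $\Gamma$-$C^*$-algebra $D$, let $C_b(E,D)$ be the algebra of bounded maps $E\to D$ that are continuous on every finite simplex, with the diagonal action. Put $\cD=C_b(E,\cA)$. Using constant maps, we regard $\beta$ as an equivariant homomorphism $\cS\to\cD$.

Recall that a $\Gamma$-$C^*$-algebra is \emph{proper} if, for some locally compact proper $\Gamma$-space $Z$, the algebra $C_0(Z)$ acts on it nondegenerately and equivariantly by central multipliers.

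\begin{prop}\label{factor}
Let $B$ be a $\Gamma$-$C^*$-algebra and $\xi\in K_*((\cS\otimes B)\rtimes_r\Gamma)$. There is an invariant ideal $J\subset\cD$, proper as a $\Gamma$-$C^*$-algebra, such that $\beta_*\xi$ lies in the image of
$$
K_*\bigl((J\otimes B)\rtimes_r\Gamma\bigr)\longrightarrow K_*\bigl((\cD\otimes B)\rtimes_r\Gamma\bigr).
$$
\end{prop}

\begin{proof}
Suspending $B$ if necessary, we may assume that $\xi\in K_1$. Let $w\in1+\cS$ be a unitary of winding number one with $w-1$ supported in $[-1/2,1/2]$. By Bott periodicity, $\xi$ is represented by $(ew+1-e)(e_0w^*+1-e_0)$, where $e\in M_N((B\rtimes_r\Gamma)^+)$ is a projection with scalar part $e_0$.

Let $U\in1+\cD$ be a unitary. Viewing $U$ and $e$ as multipliers, put
$$
y(U):=(eUe+1-e)(e_0U^*+1-e_0)\in1+M_N\bigl((\cD\otimes B)\rtimes_r\Gamma\bigr).
$$
This element is invertible if $\|[e,U]\|<1$. If $U-1$ lies in an invariant ideal $J$, then $y(U)-1$ lies in $M_N((J\otimes B)\rtimes_r\Gamma)$. Approximate $e-e_0$ within $1/4$ by a sum $\sum_{s\in S}b_su_s$, where $S$ is finite and symmetric, $b_s\in M_N(B)$, and the $u_s$ are the canonical unitaries. Then
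\begin{equation}\label{comm}
\|[e,U]\|\leq\tfrac12+\sum_{s\in S}\|b_s\|\,\|s\cdot U-U\|.
\end{equation}

Apply Proposition~\ref{maps} to this $S$ and a small $\eps$. For $\zeta\in E$, define $f_\zeta:H\to H$ by
$$
f_\zeta(P)_g:=\sqrt{\zeta_g}\;f_g\bigl(P_g/\sqrt{\zeta_g}\bigr),
$$
with the value $0$ where $\zeta_g=0$. These maps are of finite type and uniformly bounded. On each simplex they factor through a single finite-dimensional subspace and are jointly continuous in $(\zeta,P)$. Hence
$$
U_\tau(\zeta):=1+\beta_{\tau f_\zeta}(w-1),\qquad0\leq\tau\leq1,
$$
defines unitaries $U_\tau\in1+\cD$. By (B1), they form a norm-continuous path.

The map $f^\gamma_\zeta:=\gamma f_{\gamma^{-1}\zeta}\gamma^{-1}$ is given by the formula for $f_\zeta$ with $f_{\gamma^{-1}g}$ in place of $f_g$. Since $\sum_g\zeta_g=1$, we have $\|f^s_\zeta-f_\zeta\|_\infty\leq\eps$ for $s\in S$. By (B1) and \eqref{comm}, we may choose $\eps$ so that $\|[e,U_\tau]\|<1$ for all $\tau$. Therefore
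$$
\beta_*\xi=[y(U_0)]=[y(U_1)].
$$

It remains to place $U_1-1$ in a suitable ideal. Choose an even function $\phi\geq0$ in $\cS$, equal to $1$ on $[-1/2,1/2]$ and supported in $(-2/3,2/3)$. By (B2), the formula $h(\zeta)=\beta_{f_\zeta}(\phi)$ defines a central element of $\cD$. Also $h(U_1-1)=U_1-1$.

Suppose that $h\,(\gamma\cdot h)\neq0$. By (B2), there are $\zeta$ and $P$ with $|P-f_\zeta(P)|^2+|P-f^\gamma_\zeta(P)|^2<1$. Putting $P'_g=P_g/\sqrt{\zeta_g}$ on the support of $\zeta$, we get
$$
\sum_g\zeta_g\Bigl(|P'_g-f_g(P'_g)|^2+|P'_g-f_{\gamma^{-1}g}(P'_g)|^2\Bigr)<1.
$$
One of the brackets is less than $1$, so $|\gamma|=d(g,\gamma^{-1}g)\leq R$.

The translates of $h$ generate a commutative algebra $C_0(Z)$. The space $Z$ is covered by the translates of the open set $\{h>0\}$, and this set meets its $\gamma$-translate only if $|\gamma|\leq R$. So $\Gamma$ acts properly on $Z$, and $J=\overline{C_0(Z)\cD}$ is the required ideal.
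\end{proof}

\subsection{Proof of the main theorem}

We begin by stating the results from operator $K$-theory that we use. Let $\cK$ denote the compact operators on $\ell^2(\mathbb N)$, with the trivial action.

\begin{enumerate}
\item[(K1)] There is a separable $\Gamma$-$C^*$-algebra $\mathsf N$ such that the groups $\cO_*(A):=K_*((A\otimes\mathsf N)\rtimes_r\Gamma)$ and the assembly map $\mu_A$ fit into a natural long exact sequence
$$
\cdots\to\cO_{*+1}(A)\xrightarrow{\ \partial\ }K^\Gamma_*(\underline E\Gamma;A)\xrightarrow{\ \mu_A\ }K_*(A\rtimes_r\Gamma)\to\cO_*(A)\to\cdots.
$$
Here $\mathsf N$ is the cone of the Dirac morphism of Meyer and Nest \cite[Theorem~5.2]{MN}.
\item[(K2)] If $A$ is proper, then $\mu_A$ is bijective, so $\cO_*(A)=0$ \cite[Theorem~13.1]{GHT}.
\item[(K3)] An equivariant homomorphism that is an isomorphism on $K^F_*$ for every finite subgroup $F<\Gamma$ is an isomorphism on $K^\Gamma_*(\underline E\Gamma;\cdot)$ \cite{CEO}.
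\item[(K4)] A stable, split exact functor from separable $C^*$-algebras to abelian groups is homotopy invariant and takes $KK$-equivalences to isomorphisms \cite{H87,H88}.
\item[(K5)] The coarse Baum--Connes conjecture for $\Gamma$ is equivalent to the bijectivity of $\mu_A$ for $A=\ell^\infty(\Gamma,\cK)$ \cite{STY}.
\end{enumerate}
As usual, (K1)--(K3) extend to nonseparable coefficients by taking limits over separable invariant subalgebras.

\begin{proof}[Proof of Theorem~\ref{kthm}]
If $J$ is proper, then so is $J\otimes A$. Thus Proposition~\ref{factor} for $B=A\otimes\mathsf N$, together with (K2), shows that
\begin{equation}\label{zero}
\beta_*:\cO_*(\cS\otimes A)\longrightarrow\cO_*(\cD\otimes A)\quad\text{is zero for every }A.
\end{equation}

\textbf{Step one}. We prove that $\mu_A$ is injective.

Put $A'=\cA\otimes A\otimes\cK$, and let $F<\Gamma$ be finite. The functor
$$
D\longmapsto K^F_*\bigl(C_b(E,D\otimes A')\bigr),
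$$
where $D$ has the trivial action, is split exact. It is also stable: after identifying $\cK\otimes\cK$ with $\cK$, a corner embedding becomes conjugation by a constant invariant isometry. By (K4) it is homotopy invariant. The linear contraction of $E$ to the uniform measure on $F$ defines an $F$-equivariant homomorphism $C_b(E,A')\to C_b(E,C[0,1]\otimes A')$. Evaluating at the two endpoints, we conclude that the inclusion of constants $A'\to C_b(E,A')$ is an isomorphism on $K^F_*$.

By (B3) and (K3), the composition
$$
\cS\otimes A\xrightarrow{\ \beta\ }\cD\otimes A\longrightarrow C_b(E,A'),
$$
whose second map uses a rank-one projection in $\cK$, is an isomorphism on $K^\Gamma_*(\underline E\Gamma;\cdot)$. So $\beta_*$ is injective on $K^\Gamma_*(\underline E\Gamma;\cS\otimes A)$. By \eqref{zero}, $\beta_*\partial=\partial\beta_*=0$. Hence $\partial=0$ and $\mu_{\cS\otimes A}$ is injective. Up to a shift of degree, this map is $\mu_A$.

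\textbf{Step two}. We prove that $\cO_*(A)=0$ for $A=\ell^\infty(\Gamma,\cK)$.

For $D$ with the trivial action, put
$$
\mathcal F_*(D):=\cO_*\bigl(\ell^\infty(\Gamma,D\otimes\cK)\bigr).
$$
This functor is stable, as above. It has long exact sequences for extensions with a completely positive contractive section, since such a section induces an equivariant one on the algebras $\ell^\infty(\Gamma,\cdot\otimes\cK)$. So (K4) applies to it.

The natural map $\cO_*(D\otimes A)\to\mathcal F_*(D)$ is the identity for $D=\mathbb C$, and both sides vanish for the contractible algebra $D=C_0(0,1]$. It is therefore an isomorphism for $D=\cS$. By (B3) and (K4), the composition
\begin{equation}\label{iso}
\cO_*(\cS\otimes A)\longrightarrow\mathcal F_*(\cS)\xrightarrow{\ \beta_*\ }\mathcal F_*(\cA)
\end{equation}
is an isomorphism, where $\cA$ is now given the trivial action.

Identify $g\in\Gamma$ with the corresponding vertex of $E$. Then $a\mapsto(g^{-1}\cdot a(g))_{g\in\Gamma}$ is an equivariant homomorphism from $\cD$ to $\ell^\infty(\Gamma,\cA)$, where $\Gamma$ acts on the latter by translation only. It fixes the constants in $\beta(\cS)$. Hence \eqref{iso} factors through the zero map \eqref{zero}. It follows that $\cO_*(A)=0$, and (K1) and (K5) give the coarse Baum--Connes conjecture.
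\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{geom}, the group $\Gamma$ contains no expanders. So Theorem~\ref{kthm} applies.
\end{proof}

\section{New examples}

We close with examples. A subgroup that is not discrete in the $C^\infty$-topology never satisfies $(*)$, since $\kappa_r$ is bounded near the identity. Theorem~\ref{main} covers all countable subgroups of this kind, including the dense ones. Condition $(*)$ can also fail for a dynamical reason.

\begin{ex}
Let $A$ be any countably infinite group of diffeomorphisms of $S^n=\R^n\cup\{\infty\}$ supported in the annulus $\{1<|x|<2\}$, and let $\tau(x)=2x$. The group $\langle A,\tau\rangle\cong A\wr\mathbb Z$ satisfies the conclusions of Theorem~\ref{main}, but fails $(*)$ for all $\mu$, $r$ and $p$.
\end{ex}

\begin{proof}
For $a\in A$, the function $\log\kappa_r(a,\cdot)$ is bounded and vanishes outside the annulus. The translates of the annulus under $\tau$ are disjoint, so its $\tau^j_*\mu$-measure tends to $0$. The infimum in $(*)$ is therefore zero for every $a\in A$.
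\end{proof}

The method also applies to groups given without an action on a manifold.

\begin{ex}
Let $\Gamma$ be a countable group with a decreasing sequence of normal subgroups $N_l$ with trivial intersection, such that each $\Gamma/N_l$ is torsion-free and embeds coarsely into Hilbert space. Then $\Gamma$ contains no expanders. In particular, every countable residually torsion-free nilpotent group satisfies the conclusions of Theorem~\ref{main}.
\end{ex}

\begin{proof}
Let $G=\varprojlim\Gamma/N_l$, a Polish group with no nontrivial compact subgroup. Suppose that $X_j\subset\Gamma$ are expanders, and let $q,q'$ be independent and uniform in $X_j$. By \eqref{poincare}, the laws of $qq'^{-1}$ are tight in each $\Gamma/N_l$, and hence in $G$. Choose compact sets $C_i\subset G$, $i\geq1$, that these laws miss with probability at most $4^{-i}$. By Markov's inequality, there is $q_j\in X_j$ such that, for all $i$, the element $qq_j^{-1}$ misses $C_i$ with probability at most $2^{1-i}$. So the uniform measures on $X_jq_j^{-1}$ subconverge to an expanding measure $\nu$.

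Step one of Proposition~\ref{lie} applies to the projections $\pi_l:G\to\Gamma/N_l$. It shows that some $\pi_l$ is injective on a set of positive measure, so $\nu$ has an atom. The proof of Theorem~\ref{geom} now gives a contradiction, with $L$ trivial.
\end{proof}

\begin{rmk}
Theorem~\ref{geom} shows that Osajda's groups containing isometrically embedded expanders \cite{Osajda} have no faithful smooth action on a compact manifold. For earlier obstructions to volume-preserving actions, see Fisher and Silberman \cite{FS}.

Compactness is essential. Every finitely generated group is the deck group of a covering of a closed surface, and so acts faithfully on a surface. Thus Theorem~\ref{geom} fails for noncompact manifolds, and by \cite{OAI} so does Theorem~\ref{main}.

Our arguments do not decide whether countable subgroups of $\Diff(M)$ embed coarsely into Hilbert space, or whether their Baum--Connes assembly maps are surjective.
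\end{rmk}

\begin{thebibliography}{99}

\bibitem{AT} G. Arzhantseva and R. Tessera, \emph{Admitting a coarse embedding is not preserved under group extensions}, Int. Math. Res. Not. (2019); arXiv:1605.01192.

\bibitem{CEO} J. Chabert, S. Echterhoff and H. Oyono-Oyono, \emph{Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{14} (2004), 491--528.

\bibitem{Connes} A. Connes, \emph{Cyclic cohomology and the transverse fundamental class of a foliation}, Geometric methods in operator algebras (Kyoto, 1983), Longman, 1986, 52--144.

\bibitem{DT} J. Deng and G. Tian, \emph{Higher-order jet and its application to the Novikov conjecture}, arXiv:2610.40062.

\bibitem{DWY} J. Deng, Q. Wang and G. Yu, \emph{The coarse Baum--Connes conjecture for certain relative expanders}, Adv. Math. \textbf{424} (2023); arXiv:2102.10617.

\bibitem{FS} D. Fisher and L. Silberman, \emph{Groups not acting on manifolds}, Int. Math. Res. Not. (2008).

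\bibitem{Fournier} J. Fournier, \emph{Sharpness in Young's inequality for convolution}, Pacific J. Math. \textbf{72} (1977), 383--397.

\bibitem{GWXY} S. Gong, J. Wu, Z. Xie and G. Yu, \emph{The Novikov conjecture, the group of diffeomorphisms and continuous fields of Hilbert--Hadamard spaces}, arXiv:2310.01219.

\bibitem{GWY} S. Gong, J. Wu and G. Yu, \emph{The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert--Hadamard spaces}, Geom. Funct. Anal. \textbf{31} (2021), 206--267.

\bibitem{GHT} E. Guentner, N. Higson and J. Trout, \emph{Equivariant $E$-theory for $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{148} (2000), no.~703.

\bibitem{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{101} (2005), 243--268.

\bibitem{H87} N. Higson, \emph{A characterization of $KK$-theory}, Pacific J. Math. \textbf{126} (1987), 253--276.

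\bibitem{H88} N. Higson, \emph{Algebraic $K$-theory of stable $C^*$-algebras}, Adv. Math. \textbf{67} (1988), 1--140.

\bibitem{H00} N. Higson, \emph{Bivariant $K$-theory and the Novikov conjecture}, Geom. Funct. Anal. \textbf{10} (2000), 563--581.

\bibitem{HKT} N. Higson, G. Kasparov and J. Trout, \emph{A Bott periodicity theorem for infinite dimensional Euclidean space}, Adv. Math. \textbf{135} (1998), 1--40.

\bibitem{Hume} D. Hume, \emph{A continuum of expanders}, Fund. Math. \textbf{238} (2017), 143--152.

\bibitem{KY} G. Kasparov and G. Yu, \emph{The Novikov conjecture and geometry of Banach spaces}, Geom. Topol. \textbf{16} (2012), 1859--1880.

\bibitem{Mackey} G. Mackey, \emph{Borel structure in groups and their duals}, Trans. Amer. Math. Soc. \textbf{85} (1957), 134--165.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.

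\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{OAI} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Osajda} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{Sha} E. T. Shavgulidze, \emph{A measure that is quasi-invariant with respect to the action of a group of diffeomorphisms of a finite-dimensional manifold}, Dokl. Akad. Nauk SSSR \textbf{303} (1988), 811--814.

\bibitem{STY} G. Skandalis, J.-L. Tu and G. Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology \textbf{41} (2002), 807--834.

\bibitem{TY} G. Tian and G. Yu, \emph{Embedding complexity into the universal Banach space and the strong Novikov conjecture}, arXiv:2605.12930.

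\bibitem{Yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. \textbf{139} (2000), 201--240.

\end{thebibliography}

\end{document}
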